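\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb}

\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}

\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\title[Exponential sums below the critical exponent]{Loss-free bounds for exponential sums along curves below the critical exponent}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that every set of lattice points in strictly convex position in the plane is a $\Lambda(p)$ set for all $p<6$, with a constant depending only on $p$. This settles Bourgain's conjecture on subcritical Strichartz estimates on the circle, and it extends the Cooke--Zygmund bound for eigenfunctions of the two-dimensional torus from $p=4$ to all $p<6$. The same method removes the $\varepsilon$-loss from decoupling for the parabola and from Vinogradov's mean value theorem throughout their subcritical ranges.
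\end{abstract}
\maketitle

\section{Introduction}

Let $S$ be a subset of $\mathbb Z^2$ and let $p>2$. We denote by $K_p(S)$ the least constant such that
$$\Big\|\sum_{\xi\in S}a_\xi e(\xi\cdot x)\Big\|_{L^p(\mathbb T^2)}\le K_p(S)\Big(\sum_{\xi\in S}|a_\xi|^2\Big)^{\frac12}$$
for all finitely supported coefficients, where $e(t)=e^{2\pi it}$. The set $S$ is called a {\it $\Lambda(p)$ set} if $K_p(S)$ is finite. Below, $X\ll Y$ means that $X\le CY$, and subscripts show what $C$ may depend on.

Cooke \cite{Co71} and Zygmund \cite{Zy74} proved that $K_4(S)\ll1$ when $S$ lies on a circle. Consequently, every Laplace eigenfunction $\phi$ on $\mathbb T^2$ satisfies
\begin{equation}\label{Zyg}
\|\phi\|_4\ll\|\phi\|_2 .
\end{equation}
A uniform bound is expected for every finite exponent (see \cite{Bo93b}), but to our knowledge it has not been proved for any exponent greater than four.

The proof of (\ref{Zyg}) also applies to $S_N=\{(n,n^2):|n|\le N\}$, for which $K_p(S_N)$ is the constant in the Strichartz inequality on the circle. Bourgain \cite{Bo93} showed that
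\begin{equation}\label{Bou}
(\log N)^{\frac16}\ll K_6(S_N)\ll_\varepsilon N^\varepsilon,
\end{equation}
and he conjectured that there is no loss below the critical exponent:
\begin{equation}\label{conj}
K_p(S_N)\ll_p1\quad\mbox{for}~~4<p<6 .
\end{equation}
The decoupling theorem of Bourgain and Demeter \cite{BD15} contains the upper bound in (\ref{Bou}). Guth, Maldague and Wang \cite{GMW} lowered the loss to a power of $\log N$, and Guo, Li and Yung \cite{GLY} obtained $(\log N)^{2+\varepsilon}$. Recently Cushman, Demeter and Wu \cite{CDW} proved that $n$ points on a strictly convex curve have three-fold additive energy $O_\varepsilon(n^{3+\varepsilon})$, which answers a question studied by Bombieri and Bourgain \cite{BB15}. In view of the lower bound in (\ref{Bou}), interpolation between $p=4$ and $p=6$ cannot yield (\ref{conj}).

A similar gap occurs for the curve $\gamma(n)=(n,n^2,\dots,n^k)$. Let $J_{s,k}(X)$ be the number of solutions of $\sum_{i=1}^s\gamma(n_i)=\sum_{i=1}^s\gamma(n_i')$ in integers between $1$ and $X$. Wooley \cite{Wo16, Wo19} and Bourgain, Demeter and Guth \cite{BDG} proved that
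\begin{equation}\label{VMV}
J_{s,k}(X)\ll_{s,k,\varepsilon}X^{\varepsilon}\big(X^s+X^{2s-\frac{k(k+1)}2}\big).
\end{equation}
The factor $X^\varepsilon$ is known to be unnecessary for $s>k(k+1)/2$ (see \cite{BDG, Wo19}) and for $s\le k+1$ (see Vaughan and Wooley \cite{VW97}). This leaves the subcritical range $k+2\le s<k(k+1)/2$.

One step of our argument resembles the way in which Koh and Sun \cite{KS15} removed a logarithm from Dietmann's bound \cite{Di13} for the distance set of two subsets of $\mathbb F_q^d$. In place of pigeonholing, they write a second moment as a main term plus contributions of disjoint frequency classes, and they estimate these through the heaviest class. We use none of their theorems, but we make a similar estimate for a square function. If the frequencies are divided into pieces of small mass, then the square function is a main term plus a sum of functions with disjoint spectra, and that sum is smaller than its trivial bound by a power of the number of pieces. Below the critical exponent this saving outweighs all other losses.

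The paper has three results. The first, Corollary \ref{convex}, states that
$$K_p(S)\ll_p1\quad\mbox{for}~~2<p<6$$
whenever $S$ is in strictly convex position. It proves (\ref{conj}) and extends (\ref{Zyg}) to all $p<6$. The second, Corollary \ref{parabola}, is $\ell^2$ decoupling for the parabola with a bounded constant for $2\le p<6$. Both are consequences of Theorem \ref{main1}. The third, Theorem \ref{main2}, gives the true order of magnitude
$$J_{s,k}(X)\ll_{s,k}X^s\quad\mbox{for}~~s<\frac{k(k+1)}2 .$$

Several ideas are borrowed. Separating a square function into low and high frequencies is the basis of \cite{GMW}. Proposition \ref{two} rests on the $L^4$ argument of Fefferman and C\'ordoba (see \cite{Fe73}), the passage to two sets of frequencies is a broad--narrow argument in the style of Bourgain and Guth \cite{BG11}, and Proposition \ref{refined} is a form of the refined decoupling of Guth, Iosevich, Ou and Wang \cite{GIOW}. The estimates are collected in Section \ref{prelim}, and the theorems are stated and proved in Section \ref{main:thms}.

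\section{Fourier analysis of square functions}\label{prelim}

The {\it spectrum} of a function on $\mathbb R^2$ or $\mathbb T^k$ is the support of its Fourier transform. The {\it Fourier projection} onto a set is the multiplier operator given by its characteristic function. Throughout, we write $r=p/2$. The saving in both theorems comes from the following lemma.

\begin{lemma}\label{orth}
Let $2\le r<R<\infty$ and $C\ge1$. Let $\Gamma_1,\dots,\Gamma_M$ be disjoint sets of frequencies whose Fourier projections $\Pi_i$ have norm at most $C$ on $L^R$. If $G_i\in L^2\cap L^r$ has spectrum in $\Gamma_i$, then
$$\Big\|\sum_{i=1}^MG_i\Big\|_r\le CM^{1-\frac1r+\frac1R}\max_i\|G_i\|_r .$$
\end{lemma}

\begin{proof}
The map $(h_i)\mapsto\sum_i\Pi_ih_i$ has norm at most $1$ from $\ell^2(L^2)$ to $L^2$, and norm at most $C$ from $\ell^1(L^R)$ to $L^R$. Choose $t\in[0,1)$ with $\frac1r=\frac{1-t}2+\frac tR$. By complex interpolation the map has norm at most $C$ from $\ell^a(L^r)$ to $L^r$, where $\frac1a=\frac{1-t}2+t=1-\frac1r+\frac tR$. Now take $h_i=G_i$.
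\end{proof}

\subsection{Square functions in the plane}
We call nonempty compact sets $\theta_1,\dots,\theta_n\subset\mathbb R^2$ a {\it convex family} if there are $\delta>0$ and slopes $s_1<\dots<s_n$ such that
\begin{equation}\label{family}
\begin{aligned}
|v_2-s_jv_1|&\le\delta\quad\mbox{for}~~v\in\theta_j-\theta_j,\\
v_2-s_jv_1&\ge\delta\quad\mbox{for}~~v\in\theta_l-\theta_j,~~l\ne j .
\end{aligned}
\end{equation}
If $j<l$ and $v\in\theta_l-\theta_j$, then the second condition, applied to $v$ and to $-v$, gives
\begin{equation}\label{chord}
s_jv_1+\delta\le v_2\le s_lv_1-\delta,\quad\mbox{and hence}\quad v_1\ge\frac{2\delta}{s_l-s_j}.
\end{equation}

In this subsection and the next, $f_j$ is a Schwartz function with spectrum in $\theta_j$. A {\it block} is a nonempty set $\tau$ of consecutive indices. We put
$$f_\tau=\sum_{j\in\tau}f_j,\quad \Theta_\tau=\bigcup_{j\in\tau}\theta_j,\quad I_\tau=[s_{\min\tau},s_{\max\tau}],\quad m(\tau)=\sum_{j\in\tau}\|f_j\|_p^2,$$
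and we call $m(\tau)$ the {\it mass} of $\tau$. The square function of a collection $\mathcal P$ of disjoint blocks is $g_{\mathcal P}=\sum_{\tau\in\mathcal P}|f_\tau|^2$.

\begin{proposition}\label{square}
Let $2\le r<R<\infty$, and let $\mathcal P$ consist of at most $M$ disjoint blocks. Then
$$\|g_{\mathcal P}\|_r\ll_R\sum_{j=1}^n\|f_j\|_p^2+M^{1-\frac1r+\frac1R}\max_{\tau\in\mathcal P,\ |\tau|>1}\big(\|f_\tau\|_p^2+m(\tau)\big),$$
where an empty maximum is zero.
\end{proposition}

\begin{proof}
Write $|f_\tau|^2=\sum_{j\in\tau}|f_j|^2+G_\tau$. The diagonal terms contribute at most $\sum_j\|f_j\|_p^2$. We have $G_\tau=0$ if $|\tau|=1$, and $\|G_\tau\|_r\le\|f_\tau\|_p^2+m(\tau)$ in general.

Suppose that $|\tau|>1$ and $I_\tau=[a,b]$. By (\ref{chord}), the spectrum of $G_\tau$ lies in
$$\Gamma_\tau=\{v:v_1\ne0,~a<v_2/v_1<b\},$$
and these double cones are disjoint. The characteristic function of $\Gamma_\tau$ agrees almost everywhere with
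$$\tfrac12\big(1-\operatorname{sgn}(v_2-av_1)\operatorname{sgn}(v_2-bv_1)\big).$$
Each sign is a constant multiple of the symbol of a directional Hilbert transform. By the theorem of M.~Riesz, the projection onto $\Gamma_\tau$ therefore has norm $O_R(1)$ on $L^R$, and Lemma \ref{orth} applies.
\end{proof}

\subsection{Two separated blocks}
Two disjoint blocks $A,B$ are called {\it separated} if
$$\operatorname{dist}(I_A,I_B)\ge\min\{|I_A|,|I_B|\}.$$
The constant in the next estimate depends on the number of blocks in a partition, and not on their sizes. This is what allows us to partition by mass.

\begin{proposition}\label{two}
Let $5\le p\le6$. Let $A,B$ be separated, and let $\mathcal P$ be a partition of $A\cup B$ into $M$ blocks, each contained in $A$ or in $B$. Then, with an absolute implied constant,
$$\int_{\mathbb R^2}\min\{|f_A|,|f_B|\}^p\ll M^{r-2}\int_{\mathbb R^2}g_{\mathcal P}^{\,r}.$$
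\end{proposition}

\begin{proof}
The inequality is invariant under linear changes of variables. The reflection $\xi\mapsto(-\xi_1,\xi_2)$ preserves (\ref{family}) if we negate the slopes and reverse the numbering. For $d>0$, the map $\xi\mapsto(\xi_1,(\xi_2-a\xi_1)/d)$ preserves (\ref{family}) if we replace $s_j$ by $(s_j-a)/d$ and $\delta$ by $\delta/d$. Since $A,B$ are separated, we may thus assume that
$$I_A\subset[-1,0]\quad\mbox{and}\quad I_B\subset[1,\infty).$$

Write $g=g_{\mathcal P}$ and $b=p-4\in[1,2]$. Put $\ell(\tau)=\operatorname{diam}\Theta_\tau+\delta$, and list the blocks of $\mathcal P$ as $\tau_1,\dots,\tau_M$ so that $\ell_i:=\ell(\tau_i)$ is nonincreasing. Define
$$U_i=\sum_{l\le i,\ \tau_l\subset A}f_{\tau_l},\quad V_i=\sum_{l\le i,\ \tau_l\subset B}f_{\tau_l},\quad \mu_i=\min\{|U_i|,|V_i|\}.$$
Then $\mu_0=0$, $\mu_M=\min\{|f_A|,|f_B|\}$ and $\mu_i-\mu_{i-1}\le|f_{\tau_i}|$. By convexity,
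$$\mu_M^{p/b}=\sum_{i=1}^M\big(\mu_i^{p/b}-\mu_{i-1}^{p/b}\big)\le\frac pb\sum_{i=1}^M|f_{\tau_i}|\,\mu_i^{4/b}.$$
Raising this to the power $b$ and using H\"older's inequality, we get
\begin{equation}\label{tele}
\mu_M^p\ll M^{b-1}\sum_{i=1}^M|f_{\tau_i}|^b|U_i|^2|V_i|^2 .
\end{equation}

Fix an even function $\omega$ that is comparable to $(1+|x|)^{-3}$ and has spectrum in the unit disc. For instance, convolve $(1+|x|)^{-3}$ with $|\chi|^2$, where $\chi\ne0$ is a radial Schwartz function with spectrum in the disc of radius $1/2$. Put $\omega_i(x)=\ell_i^2\omega(\ell_ix)$. The spectrum of $f_{\tau_i}$ lies in a disc of radius $\ell_i$, so $|f_{\tau_i}|\ll|f_{\tau_i}|*\omega_i$. As $b\ge1$, Jensen's inequality gives
$$|f_{\tau_i}|^b\ll W_i:=|f_{\tau_i}|^b*\omega_i .$$
We claim that
\begin{equation}\label{claim}
\int W_i|U_i|^2|V_i|^2\ll\int W_i\,g^2 .
\end{equation}

The left side is a sum of integrals $\int W_if_\sigma\overline{f_{\sigma'}}f_\rho\overline{f_{\rho'}}$, where $\sigma,\sigma'\subset A$ and $\rho,\rho'\subset B$ are among $\tau_1,\dots,\tau_i$. Such an integral vanishes unless there are $v\in\Theta_\sigma-\Theta_{\sigma'}$ and $w\in\Theta_\rho-\Theta_{\rho'}$ with $|v+w|\le\ell_i$. By (\ref{family}) and (\ref{chord}), the vector $v$ lies within $\delta$ of a line through the origin with slope in $[-1,0]$, and $w$ lies within $\delta$ of one with slope in $[1,\infty)$. The sine of the angle between these lines is at least $1/\sqrt2$. Since $\delta\le\ell_i$, it follows that
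\begin{equation}\label{short}
|v|,|w|\le\sqrt2\,(\ell_i+2\delta)+\delta<6\ell_i .
\end{equation}

By (\ref{chord}), the projections of the sets $\theta_j$, $j\in A$, to the first axis occur in increasing order, with gaps at least $\delta$. Also $|z|\le2|z_1|+\delta$ for every $z\in\Theta_A-\Theta_A$, so the projection of $\Theta_\tau$ has diameter at least $(\operatorname{diam}\Theta_\tau-\delta)/2$ when $\tau\subset A$. Hence each block $\tau$ strictly between $\sigma$ and $\sigma'$, together with the gap that follows it, contributes at least $\ell(\tau)/2$ to $|v_1|$. By (\ref{short}), at most $11$ of the blocks $\tau_1,\dots,\tau_i$ lie strictly between $\sigma$ and $\sigma'$.

The same conclusion holds for $\rho$ and $\rho'$. Here we project to the second axis, where (\ref{chord}) again gives gaps at least $\delta$, and we use $|z|\le2|z_2|+\delta$ for $z\in\Theta_B-\Theta_B$. Thus each block has at most $25$ possible partners. The sum of $|f_\sigma||f_{\sigma'}|$ over the possible pairs is then at most $25g$, and so is the sum of $|f_\rho||f_{\rho'}|$. This proves (\ref{claim}).

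Let $\mathcal M$ be the Hardy--Littlewood maximal operator. We have
$$\int W_i\,g^2\ll\int|f_{\tau_i}|^b\mathcal M(g^2)\quad\mbox{and}\quad\sum_{i=1}^M|f_{\tau_i}|^b\le M^{1-\frac b2}g^{\frac b2}.$$
Together with (\ref{tele}) and (\ref{claim}), these give
$$\int\mu_M^p\ll M^{\frac b2}\int g^{\frac b2}\mathcal M(g^2)\le M^{\frac b2}\big\|g^{\frac b2}\big\|_{p/b}\big\|\mathcal M(g^2)\big\|_{p/4}\ll M^{\frac b2}\int g^r,$$
where the maximal theorem applies because $p/4\ge5/4$. Finally, $b/2=r-2$.
\end{proof}

\subsection{Square functions for the moment curve}
Fix $k\ge2$ and a prime $\varpi>k$, and write $P=k(k+1)$. Constants in this subsection may depend on $k$, $\varpi$ and $p$. Given a finite sum $u(x)=\sum_na_ne(\gamma(n)\cdot x)$ on $\mathbb T^k$ and a modulus $q=\varpi^h$ with $h\ge1$, we put
$$u_c(x)=\sum_{n\equiv c\ (\mathrm{mod}\ q)}a_ne(\gamma(n)\cdot x)\quad(0\le c<q),\qquad g=\sum_c|u_c|^2 .$$

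\begin{proposition}\label{square2}
If $4\le p<\infty$, then $\|g\|_r\ll\|u\|_2^2+q^{1-\frac1p}\max_c\|u_c\|_p^2$.
\end{proposition}

\begin{proof}
We have $g=\|u\|_2^2+\sum_cG_c$, where $G_c=|u_c|^2-\|u_c\|_2^2$ and $\|G_c\|_r\le2\|u_c\|_p^2$. A frequency of $G_c$ has the form $v=\gamma(n)-\gamma(n')$ with $n\ne n'$ and $n\equiv n'\equiv c\pmod q$. Thus $v_1\ne0$, and $qv_1$ divides $v_2-2cv_1$. For fixed $c$, consider the subgroups
\begin{align*}
H_j&=\{v\in\mathbb Z^k:\varpi^j\mid v_1,~~\varpi^jq\mid v_2-2cv_1\},\\
H_j'&=\{v\in H_j:\varpi^{j+1}\mid v_1\}.
\end{align*}
For large $J$, the spectrum of $G_c$ lies in $\Gamma_c=\bigcup_{0\le j\le J}(H_j\setminus H_j')$. If $v\in\Gamma_c\cap\Gamma_{c'}$ and $\varpi^j$ exactly divides $v_1$, then $\varpi^jq\mid2(c-c')v_1$, and so $c=c'$. Hence the sets $\Gamma_c$ are disjoint.

The Fourier projection onto a subgroup is a conditional expectation, and $H_0\supset H_0'\supset H_1\supset H_1'\supset\cdots$. Therefore the projection onto $\Gamma_c$ is a finite martingale transform with coefficients $0$ and $1$. By Burkholder's inequality \cite{Bu66}, its norm on $L^p$ is $O_p(1)$. We conclude by Lemma \ref{orth} with $R=p$.
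\end{proof}

The next lemma is the one deep result that we quote, and it is needed only for Theorem \ref{main2}. It is Wooley's form of $\varpi$-adic decoupling \cite[Theorem 3.1 and Corollary 3.2]{Wo19}.

\begin{lemma}\label{wooley}
Let $Q$ be a power of $\varpi$ and let $(b_n)$ be finitely supported. For $c$ modulo $Q$, put
$$S_c(z)=\sum_{n\equiv c\ (\mathrm{mod}\ Q)}b_ne\big(z\cdot\gamma(n)/Q^k\big),\qquad w_c=\sum_{n\equiv c\ (\mathrm{mod}\ Q)}|b_n|^2,$$
and suppose that every $w_c$ is positive. If $\mathbb E_z$ is the average over $z\in\{1,\dots,Q^k\}^k$, then for each $\varepsilon>0$,
\begin{equation}\label{dec}
\Big(\sum_cw_c\Big)^{1-\frac P2}\,\mathbb E_z\Big|\sum_cS_c(z)\Big|^P\ll_\varepsilon Q^\varepsilon\sum_cw_c^{1-\frac P2}\,\mathbb E_z|S_c(z)|^P .
\end{equation}
\end{lemma}

It follows that (\ref{dec}) holds for {\it arbitrary} positive weights $w_c$. Indeed, placing coefficients $t$ and $-t$ at two unused integers congruent to $c$ modulo $Q^k$ leaves $S_c$ unchanged and increases $w_c$ by $2t^2$. In this way $(w_c)$ can be made a large multiple of any positive vector, and both sides of (\ref{dec}) are homogeneous of the same degree in the weights.

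\begin{proposition}\label{refined}
If $2<p<P$ and $\varepsilon>0$, then
$$\int_{\mathbb T^k}|u|^p\ll_\varepsilon\Big(q^{r-1+\varepsilon}\sum_c\|u_c\|_p^p\Big)^{\frac pP}\Big(\int_{\mathbb T^k}g^r\Big)^{1-\frac pP}.$$
\end{proposition}

\begin{proof}
Fix $\lambda>0$ and put $w_c(x)=|u_c(x)|^2+\lambda^2/q$. If $0\le j\le h$ and $\sigma$ is a residue class modulo $\varpi^j$, let $u_\sigma$ and $w_\sigma$ be the sums of $u_c$ and $w_c$ over $c\in\sigma\cap[0,q)$. Define
$$T_j=\sum_{\sigma\ (\mathrm{mod}\ \varpi^j)}\int_{\mathbb T^k}|u_\sigma|^Pw_\sigma^{1-\frac P2}.$$
Suppose that $i=\lfloor(h-j)/k\rfloor\ge1$, and let $Q=\varpi^i$. We first show that
\begin{equation}\label{step}
T_j\ll_\varepsilon Q^\varepsilon T_{j+i}.
\end{equation}

Fix $\sigma=n_0+\varpi^j\mathbb Z$, and write $n^*=(n-n_0)/\varpi^j$ for $n\in\sigma$. For each $z$, the expression $z\cdot\gamma(n^*)/Q^k$ is a polynomial in $n$ of degree at most $k$. So there are $y_z\in\mathbb R^k$ and $\kappa_z\in\mathbb R$ with
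$$\gamma(n)\cdot y_z=\kappa_z+z\cdot\gamma(n^*)/Q^k\quad\mbox{for all}~~n\in\sigma .$$
If $c\in\sigma$ and $n\equiv c\pmod q$, then $n^*\equiv c^*\pmod{Q^k}$, because $ki\le h-j$. Hence
$$u_c(x+y_z)=e(\kappa_z)\,e\big(z\cdot\gamma(c^*)/Q^k\big)\,u_c(x),\qquad w_c(x+y_z)=w_c(x).$$
The classes $\sigma'\subset\sigma$ modulo $\varpi^{j+i}$ correspond to the classes of $c^*$ modulo $Q$. For fixed $x$, we apply (\ref{dec}) with coefficients $b_{c^*}=u_c(x)$ and weights $w_{\sigma'}(x)$. This gives
$$\mathbb E_z\big(|u_\sigma|^Pw_\sigma^{1-\frac P2}\big)(x+y_z)\ll_\varepsilon Q^\varepsilon\sum_{\sigma'\subset\sigma}\mathbb E_z\big(|u_{\sigma'}|^Pw_{\sigma'}^{1-\frac P2}\big)(x+y_z).$$
Integrating in $x$ and summing over $\sigma$, we obtain (\ref{step}).

Start from $j=0$ and repeat (\ref{step}) until $h-j<k$. Since $i\ge(h-j)/(2k)$, there are $O(\log2h)$ steps. The product of their implied constants is thus $O_\varepsilon(q^\varepsilon)$, and the product of the moduli $Q$ is at most $q$. Once $h-j<k$, each $\sigma$ contains fewer than $\varpi^k$ residues $c$, and $w_\sigma\ge w_c$, so that $T_j\ll T_h$. After renaming $\varepsilon$, we have, uniformly in $\lambda$,
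\begin{equation}\label{lambda}
\int|u|^P(g+\lambda^2)^{1-\frac P2}\ll_\varepsilon q^\varepsilon\sum_c\int|u_c|^P\big(|u_c|^2+\lambda^2/q\big)^{1-\frac P2}.
\end{equation}

Since $2<p<P$, there is a finite $C=C(p,k)>0$ such that
$$\int_0^\infty\lambda^{p-3}\big(a+\lambda^2/t\big)^{1-\frac P2}\,d\lambda=Ct^{r-1}a^{\frac{p-P}2}\quad\mbox{for}~~a,t>0 .$$
We may assume that $u\not\equiv0$, so that $g>0$ almost everywhere. Integrating (\ref{lambda}) against $\lambda^{p-3}d\lambda$ gives
$$\int|u|^Pg^{\frac{p-P}2}\ll_\varepsilon q^{r-1+\varepsilon}\sum_c\|u_c\|_p^p .$$
It remains to apply H\"older's inequality to $|u|^p=\big(|u|^Pg^{\frac{p-P}2}\big)^{\frac pP}(g^r)^{1-\frac pP}$.
\end{proof}

\section{Exponential sums: Main results}\label{main:thms}

We first record two elementary facts about blocks.

\begin{lemma}\label{blocks}
(1) Let $M$ be a positive integer. A block of mass at most $1$ can be partitioned into at most $3M$ blocks, each of which is a singleton or has mass at most $1/M$.

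(2) Among any four disjoint blocks, some two are separated.
\end{lemma}

\begin{proof}
For (1), let $t_j$ be the total mass of the indices of the block up to and including $j$. Mark $j$ if $(t_{j-1},t_j]$ contains a multiple of $1/M$. At most $M$ indices are marked, and we take them as singletons. The other indices form at most $M+1$ runs, each of mass less than $1/M$.

For (2), let the blocks be $\tau_1,\tau_2,\tau_3,\tau_4$ in increasing order. If $|I_{\tau_2}|\ge|I_{\tau_3}|$, then $\operatorname{dist}(I_{\tau_1},I_{\tau_3})\ge|I_{\tau_3}|$. Otherwise $\operatorname{dist}(I_{\tau_2},I_{\tau_4})\ge|I_{\tau_2}|$.
\end{proof}

\begin{theorem}\label{main1}
Let $5\le p<6$. If $\theta_1,\dots,\theta_n$ is a convex family and $f_j$ is a Schwartz function with spectrum in $\theta_j$, then
$$\Big\|\sum_{j=1}^nf_j\Big\|_{L^p(\mathbb R^2)}\le C_p\Big(\sum_{j=1}^n\|f_j\|_{L^p(\mathbb R^2)}^2\Big)^{\frac12},$$
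where $C_p$ depends only on $p$.
\end{theorem}

\begin{proof}
Fix the family, and let $D$ be the least number $\ge1$ that can serve as the constant for it. Then $D\le\sqrt n$, and $\|f_\tau\|_p^2\le D^2m(\tau)$ for every block $\tau$. Put $f=\sum_jf_j$, and normalize the total mass to be $1$. Let $K$ and $M$ be positive integers, to be chosen below.

Let $A,B$ be separated blocks. We partition each of them by Lemma \ref{blocks} (1) with parameter $M$, which gives a collection $\mathcal P$ of at most $6M$ blocks. Take $R=6/(3-r)$, so that $R>r$ and $r/R\le(3-r)/2$. By Proposition \ref{square},
$$\|g_{\mathcal P}\|_r\ll_p1+M^{-\frac1r+\frac1R}D^2 .$$
Proposition \ref{two} now yields
\begin{equation}\label{broad}
\int\min\{|f_A|,|f_B|\}^p\ll_pM^{r-2}+M^{r-3+\frac rR}D^p\le M+M^{-\frac{6-p}4}D^p .
\end{equation}

Next, let $\mathcal Q$ be a partition of $\{1,\dots,n\}$ given by Lemma \ref{blocks} (1) with parameter $K$. At a given point, consider four blocks of $\mathcal Q$ with the largest values of $|f_\tau|$. By Lemma \ref{blocks} (2), two of them, say $A$ and $B$, are separated. Every value other than the three largest is at most $\min\{|f_A|,|f_B|\}$. Therefore
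\begin{equation}\label{bn}
|f|\le3\max_{\tau\in\mathcal Q}|f_\tau|+3K\max_{A,B\in\mathcal Q\ \mathrm{separated}}\min\{|f_A|,|f_B|\}.
\end{equation}
If $\mathcal Q$ has fewer than four blocks, the first term alone suffices. Treating the singletons separately, we have
$$\int\max_{\tau\in\mathcal Q}|f_\tau|^p\le\sum_j\|f_j\|_p^p+D^p\sum_{\tau\in\mathcal Q,\ |\tau|>1}m(\tau)^r\le1+K^{1-r}D^p .$$
There are at most $9K^2$ pairs in (\ref{bn}), and $(r-1)/p\ge3/10$. Hence, by (\ref{broad}),
$$\|f\|_p\le3+3K^{-\frac3{10}}D+CK^2\big(M^{\frac1p}+M^{-\frac{6-p}{4p}}D\big),$$
where $C$ depends only on $p$.

Choose $K$ so that $3K^{-3/10}\le1/4$, and then choose $M$ so that $CK^2M^{-(6-p)/(4p)}\le1/4$. We obtain $\|f\|_p\le C'+D/2$, where $C'\ge3$ depends only on $p$. Taking the supremum over $f$ gives $D\le C'+D/2$. Since $D$ is finite, $D\le2C'$.
\end{proof}

A set is in {\it strictly convex position} if none of its points lies in the convex hull of the others.

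\begin{corollary}\label{convex}
Let $2<p<6$. If $S\subset\mathbb Z^2$ is in strictly convex position, then $K_p(S)\ll_p1$. In particular,
$$\Big\|\sum_{n\in\mathbb Z}a_ne(nx+n^2t)\Big\|_{L^p(\mathbb T^2)}\ll_p\Big(\sum_{n\in\mathbb Z}|a_n|^2\Big)^{\frac12}.$$
Moreover, every Laplace eigenfunction $\phi$ on a flat two-dimensional torus with normalized measure satisfies $\|\phi\|_p\ll_p\|\phi\|_2$.
\end{corollary}

\begin{proof}
We prove the first assertion with $\mathbb Z^2$ replaced by an arbitrary lattice. The other two then follow, because subsets of a parabola or a circle are in strictly convex position. By H\"older's inequality we may take $p\ge5$, and we may take $S$ finite. After a rotation, its points have distinct first coordinates. Splitting $S$ in two and reflecting one part, we may assume that it consists of points $\xi_1,\dots,\xi_n$, ordered from left to right, such that the slopes $t_j$ of the segments $[\xi_j,\xi_{j+1}]$ strictly increase.

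Choose $s_1<t_1<s_2<\dots<t_{n-1}<s_n$. For some $\delta>0$ we then have $v_2-s_jv_1\ge2\delta$ whenever $v=\xi_l-\xi_j$ and $l\ne j$. So the closed discs of radius $\eta$ about the points $\xi_j$ form a convex family for all small $\eta>0$. Let $\psi$ be a Schwartz function with spectrum in the unit disc and $\|\psi\|_p=1$. Theorem \ref{main1}, applied to $f_j(x)=a_je(\xi_j\cdot x)\psi(\eta x)$, gives
$$\eta^2\int_{\mathbb R^2}\Big|\sum_ja_je(\xi_j\cdot x)\Big|^p|\psi(\eta x)|^p\,dx\le C_p^p\Big(\sum_j|a_j|^2\Big)^{\frac p2}.$$
As $\eta\to0$, the left side tends to the mean of the periodic function $|\sum_ja_je(\xi_j\cdot x)|^p$.
\end{proof}

\begin{remark}
By (\ref{Bou}), the range is sharp: $\{(n,n^2):n\in\mathbb Z\}$ is a $\Lambda(p)$ set exactly when $p<6$. Since $\|u\|_6^6\le\|u\|_\infty^{6-p}\|u\|_p^p$, the corollary also gives $K_6(S)\ll_\varepsilon|S|^\varepsilon$, which contains the energy bound of \cite{CDW} for lattice points. We obtain no uniform bound for eigenfunctions when $p\ge6$. Nor do we treat Bourgain's conjecture for higher-dimensional paraboloids; see Lewko \cite{Le26} for its connection with restriction over finite fields.
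\end{remark}

\begin{corollary}\label{parabola}
Let $2\le p<6$, and partition $[0,1]$ into intervals $I$ of length $\rho$. If $f_I$ is a Schwartz function with spectrum in $\{\xi:\xi_1\in I,~|\xi_2-\xi_1^2|\le\rho^2\}$, then, uniformly in $\rho$,
$$\Big\|\sum_If_I\Big\|_p\ll_p\Big(\sum_I\|f_I\|_p^2\Big)^{\frac12}.$$
\end{corollary}

\begin{proof}
Let $c$ be the center of $I$. Put $L_I(\xi)=\xi_2-2c\xi_1+c^2=(\xi_2-\xi_1^2)+(\xi_1-c)^2$ and
$$\theta_I=\{\xi:|\xi_1-c|\le\rho,~|L_I(\xi)|\le4\rho^2\}.$$
On each $\theta_I$ we have $|\xi_2-\xi_1^2|\le5\rho^2$. So $L_I\ge20\rho^2$ on $\theta_{I'}$ if the centers of $I$ and $I'$ are at least $6\rho$ apart. Hence the parallelograms $\theta_I$ split into at most six convex families, with slopes $2c$ and $\delta=8\rho^2$.

The spectrum of $f_I$ lies in the concentric parallelogram of half the size. Thus $f_I=\psi_I*f_I$ for a Schwartz function $\psi_I$ with spectrum in $\theta_I$ and $\|\psi_I\|_1\ll1$. The map $(h_I)\mapsto\sum_I\psi_I*h_I$ has norm $O_p(1)$ from $\ell^2(L^p)$ to $L^p$ for $5\le p<6$ by Theorem \ref{main1}, and for $p=2$ by Plancherel's theorem. Interpolation covers the remaining exponents.
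\end{proof}

We turn to the moment curve.

\begin{theorem}\label{main2}
Let $k\ge2$ and $0<p<k(k+1)$. If $X\ge1$ and $|a_n|\le1$, then
$$\int_{\mathbb T^k}\Big|\sum_{1\le n\le X}a_ne(x_1n+\dots+x_kn^k)\Big|^p\,dx\ll_{p,k}X^{\frac p2}.$$
In particular, $J_{s,k}(X)\ll_{s,k}X^s$ for every positive integer $s<k(k+1)/2$.
\end{theorem}

\begin{proof}
By H\"older's inequality we may assume that $4\le p<P$. Let $\varpi$ be the least prime greater than $k$. For $m\ge0$, let $E_m$ be the supremum of $\|u\|_p^p$ over all sums
$$u(x)=\varpi^{-\frac m2}\sum_{0\le n<\varpi^m}a_ne(\gamma(n)\cdot x),\qquad|a_n|\le1 .$$
Since some power of $\varpi$ lies in $(X,\varpi X]$, it suffices to show that $E_m$ is bounded.

Let $q=\varpi^h$ and $m>h$. We have $\gamma(c+qn)=\gamma(c)+T_c\gamma(n)$, where $T_c$ is a triangular integer matrix with nonzero determinant. Its transpose preserves the Haar measure on $\mathbb T^k$, and therefore
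$$\|u_c\|_p^p\le q^{-r}E_{m-h}\quad\mbox{for}~~0\le c<q .$$
As $\|u\|_2\le1$, Proposition \ref{square2} gives $\int g^r\ll1+q^{-1/2}E_{m-h}$. Put $\vartheta=1-p/P>0$, and apply Proposition \ref{refined} with $\varepsilon=\vartheta/4$. We find that
\begin{equation}\label{rec}
E_m\le Cq^{\frac\vartheta4}E_{m-h}^{1-\vartheta}\big(1+q^{-\frac12}E_{m-h}\big)^\vartheta,
\end{equation}
where $C$ depends only on $p$ and $k$.

Fix $h$ so large that $2Cq^{-\vartheta/4}\le1$. We show by induction that $E_m\le q^r$ for all $m$. For $m\le h$ this follows from $|u|\le\varpi^{m/2}$. For $m>h$, the inequality (\ref{rec}) and the induction hypothesis give
$$E_m\le Cq^{\frac\vartheta4}q^{r(1-\vartheta)}\big(2q^{r-\frac12}\big)^\vartheta\le2Cq^{-\frac\vartheta4}q^r\le q^r .$$
The bound for $J_{s,k}(X)$ is the case $a_n=1$, $p=2s$.
\end{proof}

\begin{remark}
The diagonal solutions show that $J_{s,k}(X)\gg X^s$. Together with the known supercritical case of (\ref{VMV}), Theorem \ref{main2} thus determines the order of magnitude of $J_{s,k}(X)$ for every $s\ne k(k+1)/2$. It does not give the expected subcritical asymptotic formula $J_{s,k}(X)\sim s!X^s$. For $k\ge3$ it is also not a $\Lambda(p)$ estimate, since the coefficients are normalized in $\ell^\infty$ rather than in $\ell^2$.
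\end{remark}

\end{document}
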